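\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{On the Floquet Rigidity of Trigonometric Polynomial Potentials of the Multidimensional Schr\"odinger Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a real trigonometric polynomial potential shares its band functions with only finitely many bounded potentials modulo translations, unless it splits off a one-dimensional summand in an orthogonal variable. This holds in every dimension and for every lattice, with no assumption of smallness or genericity.
\end{abstract}

\section{Introduction}

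Consider the operator
\[
L(q)=-\Delta+q(x),\qquad x\in\R^d,\quad d\ge2,
\]
where $q$ is real, bounded and periodic with respect to a lattice $\Omega$. Let $\Gamma=\{\gamma:\gamma\cdot\Omega\subset2\pi\Z\}$ be the dual lattice, give $F=\R^d/\Omega$ total measure $1$, and write $q=\sum_{\gamma\in\Gamma}q_\gamma e^{i\gamma\cdot x}$. The band functions of $q$ are the eigenvalues, counted with multiplicity, of the operators
\[
L_k(q)=(-i\nabla+k)^2+q\quad\text{in }L_2(F),\qquad k\in\R^d.
\]
Let $\Iso(q)$ be the set of all real bounded $\Omega$-periodic potentials with the same band functions as $q$. Following \cite{ERT}, we call $q$ \emph{Floquet rigid} if $\Iso(q)$ is finite modulo translations. Section 2 contains the main results and their proofs. The lemmas are proved in Section 3, and two auxiliary computations are placed in the appendices.

Choose one primitive vector $\delta\in\Gamma$ on each line spanned by a vector of $\Gamma$. Then
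\[
q(x)=q_0+\sum_\delta Q_\delta(\delta\cdot x),\qquad Q_\delta(\zeta)=\sum_{n\ne0}q_{n\delta}e^{in\zeta}.
\]
We call $\delta$ a \emph{direction} of $q$ if $Q_\delta\ne0$. Two vectors are \emph{oblique} if they are neither parallel nor orthogonal. A direction of $q$ is \emph{isolated} if it is orthogonal to all other directions of $q$. Thus $q$ has an isolated direction exactly when $q=f(x_1)+g(x_2,\dots,x_d)$ in some orthonormal coordinates, with $f$ nonconstant.

In dimension one the isospectral set is a torus whose dimension is the number of open gaps \cite{MT}. Eskin, Ralston and Trubowitz \cite{ERT} discovered that rigidity occurs in higher dimensions. For planar lattices satisfying
\begin{equation}\label{lattice}
\omega,\omega'\in\Omega,\quad|\omega|=|\omega'|\quad\Longrightarrow\quad\omega'=\pm\omega,
\end{equation}
they found a dense set of rigid analytic potentials. Waters \cite{W} enlarged this set, and Gordon and Kappeler \cite{GK} studied rectangular lattices. For $d=3$, Veliev reconstructed a dense class of trigonometric polynomials from the band functions, up to translation and inversion (see \cite{V2} and the references there). These dense classes are obtained by imposing nondegeneracy conditions. The problem of deciding which potentials are rigid, and whether separation of variables is the only source of isospectral families, has remained open (cf.\ \cite[Section 5]{Ku}). To our knowledge it was open even for trigonometric polynomials.

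We solve this problem for all real trigonometric polynomials $q$:
\[
q\text{ is Floquet rigid}\iff q\text{ has no isolated direction}.
\]
The competing potentials are only assumed to be bounded. In the rigid case the number of translation classes in $\Iso(q)$ has a bound depending only on the lattice and the frequencies of $q$. In the other case $\Iso(q)$ is a finite union of products of a translation orbit with one-dimensional isospectral tori. We do not treat general smooth $q$, and we do not decide when the only classes are those of $q(x)$ and $q(-x)$.

The plan of the proof is as follows. Let $\tilde q\in\Iso(q)$. The one-dimensional theory shows that $\tilde q$ is meromorphic in $\C^d$, with poles on hyperplanes. This theory alone cannot exclude the poles, as the examples of \cite{HV} show. The second order term in the splitting of two bands at a diffraction plane forces the polar hyperplanes to be parallel or orthogonal, and finite in number modulo periods. This confines $\Iso(q)$ to a finite-dimensional family. The higher order terms of the splitting imply that the heat coefficients of $\tilde q$ have no residues, so the heat invariants can be computed on complex translates of $F$. A theorem of Duistermaat and van der Kallen \cite{DK} then shows that the translation invariants of the polynomial part of $\tilde q$ are bounded on a complex algebraic variety. Hence they take finitely many values.

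\section{Proofs of the Main Results}

For a subspace $P$ spanned by vectors of $\Gamma$, put $q^P=\sum_{\gamma\in\Gamma\cap P}q_\gamma e^{i\gamma\cdot x}$. This is an average of translates of $q$. We regard it as a periodic potential on $P$ with dual lattice $\Gamma\cap P$. For smooth potentials the reduction in the next lemma is due to \cite{ERT}.

\begin{lemma}\label{L1}
If $\tilde q\in\Iso(q)$, then $L_k(q)$ and $L_k(\tilde q)$ have the same eigenvalues, with algebraic multiplicities, for all $k\in\C^d$. Moreover, $\tilde q_0=q_0$ and $\tilde q^P\in\Iso(q^P)$ for every $P$.
\end{lemma}

In the rest of this section $q$ is a real trigonometric polynomial and $\tilde q\in\Iso(q)$. We may assume $q_0=\tilde q_0=0$. A Hill operator with no open gaps has constant potential (Borg's theorem), so Lemma \ref{L1} shows that $q$ and $\tilde q$ have the same directions. The case $q=0$ is therefore trivial. Otherwise let $N$ be the largest degree of the $Q_\delta$, and put
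\[
S=\{n\delta:\ \delta\text{ is a direction of }q,\ 0<|n|\le2N\}.
\]

Let $s$ be one of a system of orthonormal coordinates. We say that a meromorphic potential satisfies the \emph{locus equations} of order $m\ge1$ on the hyperplane $s=s_0$ (see \cite{DG,CFV}) if, near its generic points, the potential has the form
\begin{equation}\label{locus}
\frac{m(m+1)}{(s-s_0)^2}+v,\qquad v\text{ holomorphic},\quad
\partial_s^{2l-1}v\big|_{s=s_0}=0\quad(1\le l\le m).
\end{equation}

\begin{lemma}\label{L2}
Let $Q$ be a real trigonometric polynomial of degree at most $N$. Let $\tilde Q\in L_2(\R/2\pi\Z)$ be real with zero mean, and suppose that $-d^2/d\zeta^2+\tilde Q$ and $-d^2/d\zeta^2+Q$ have the same gap lengths. Then $\tilde Q=-2(\log\tau)''$, where $\tau$ is entire, $2\pi$-periodic, positive on $\R$, and
\begin{equation}\label{growth}
\log|\tau(\zeta)|\le C(1+\eta^2)e^{2N|\eta|},\qquad\eta=\im\zeta.
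\end{equation}
At each pole $\tilde Q$ satisfies the locus equations of some order.
\end{lemma}

Applying this to $|\delta|^{-2}\tilde Q_\delta$, we get $\tilde Q_\delta=-2|\delta|^2(\log\tau_\delta)''$. In particular $\tilde q$ is real-analytic. The poles of $\tilde Q_\delta$ are nonreal, come in conjugate pairs, and are double with positive leading coefficient. We call $\delta$ \emph{polar} if $\tilde Q_\delta$ has a pole.

For vectors of a plane, $\alpha\wedge\beta$ denotes their determinant in a fixed orthonormal basis.

\begin{lemma}\label{L3}
Let $\dim P=2$, and let $\gamma\in\Gamma\cap P$, $\gamma\neq0$, be parallel to no direction of $q$. Put
\[
W_\gamma(q^P)=\sum_{\substack{\alpha,\beta\in\Gamma\cap P\\ \alpha+\beta=\gamma,\ \alpha\wedge\beta\ne0}}
\frac{\alpha\cdot\beta}{(\alpha\wedge\beta)^2}\,q_\alpha q_\beta .
\]
Then $|W_\gamma(\tilde q^P)|=|W_\gamma(q^P)|$.
\end{lemma}

\begin{theorem}\label{T1}
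If $q$ has no isolated direction, then
\begin{equation}\label{form}
\tilde q(x)=p(x)+\sum_{j=1}^J\frac{m_j(m_j+1)|\delta_j|^2}{4\sin^2\frac12(\delta_j\cdot x-\zeta_j)} .
\end{equation}
Here $p$ is a real trigonometric polynomial with frequencies in $S$, any two of the directions $\delta_j$ are equal or orthogonal, and the pairs $(\delta_j,e^{i\zeta_j})$ are distinct. The number $J\ge0$ is bounded in terms of $S$. Once $p$ and the $\delta_j$ are given, the number of possibilities for each $z_j=e^{i\zeta_j}$ is also bounded in terms of $S$.
\end{theorem}

\begin{proof}
\emph{Step 1: an identity on the polar lines.} Let $P$ be a plane containing $n\ge2$ directions of $q$. In Steps 1 and 2 we work in $P$ and consider only these directions. The function $U_\delta=-2|\delta|^2\tau_\delta'/\tau_\delta$ is the primitive of $\tilde Q_\delta$ with zero mean. Put
\[
\Phi(x)=\sum_{\delta\ne\delta'}\frac{\delta\cdot\delta'}{(\delta\wedge\delta')^2}\,
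U_\delta(\delta\cdot x)U_{\delta'}(\delta'\cdot x),\qquad X_\delta=\delta\wedge\nabla .
\]
Off the lines $\R\delta$ the Fourier coefficients of $\Phi$ are $-W_\gamma(\tilde q^P)$. By Lemma \ref{L3}, only finitely many of these are nonzero. Hence $(\prod_\delta X_\delta)\Phi$ is a trigonometric polynomial, and so has no poles in $\C^2$.

Let $\ell=\{\delta\cdot x=\zeta_0\}\subset\C^2$, where $\zeta_0$ is a pole of $\tilde Q_\delta$. Near a generic point of $\ell$ we have $\Phi=2U_\delta\Phi_1+\Phi_2$, where $\Phi_1=\sum_{\delta'\ne\delta}(\delta\cdot\delta')(\delta\wedge\delta')^{-2}U_{\delta'}$ and $\Phi_2$ are holomorphic. The field $X_\delta$ annihilates $U_\delta$, and the other $n-1$ fields are transversal to $\ell$. So the coefficient of the pole of order $n$ in $(\prod X_{\delta'})\Phi$ is a nonzero multiple of $X_\delta\Phi_1|_\ell$. It must vanish, that is,
\begin{equation}\label{line}
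\sum_{\delta'\ne\delta}\frac{\delta\cdot\delta'}{\delta\wedge\delta'}\,\tilde Q_{\delta'}(\delta'\cdot x)=0\qquad\text{on }\ell .
\end{equation}

\emph{Step 2: distinct polar directions are orthogonal.} Suppose that $P$ contains two oblique polar directions. Then every polar direction in $P$ is oblique to at least one of these two. By the \emph{shadow} of a polar line $\ell$ we mean the real line $\im\ell=\{y:\delta\cdot y=\im\zeta_0\}$. The shadows form a locally finite family which is symmetric about the origin and avoids it. Let $h>0$ be the least distance from the origin to a shadow, and choose orthonormal coordinates in which $y_1=\pm h$ are shadows.

Among the points where these two lines meet shadows oblique to them, take one with the least $|y_2|$. After reflecting the axes we may assume that it is $(h,t)$, $t\ge0$. Take polar lines $\ell,\ell'$ whose shadows are $y_1=h$ and an oblique line through $(h,t)$. They meet at a point $x^0\in\C^2$ with $\im x^0=(h,t)$.

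Substitute $x=x^0+(0,w)$ in \eqref{line} and take the coefficient of $w^{-2}$. We obtain $\sum b_{\delta'}\,\delta_1'/\delta_2'=0$, where the sum runs over the polar lines through $x^0$ other than $\ell$, and all $b_{\delta'}>0$. The term of $\ell'$ is nonzero, so terms of both signs occur. Hence some shadow of positive slope passes through $(h,t)$. It meets $y_1=-h$ at a height less than $t$, and so at a height at most $-t$, by the choice of $t$. Therefore it meets the segment $[-h,h]\times\{0\}$. Since it is not vertical, its distance from the origin is less than $h$. This is a contradiction.

\emph{Step 3: the number of poles.} Suppose first that $\tau_\delta$ has finitely many zeros modulo $2\pi$. Then $\tau_\delta=e^{f}R(e^{i\zeta})$, where $R$ is a Laurent polynomial and $f$ is entire and periodic. By \eqref{growth} and the Borel--Carath\'eodory inequality, $|f(\zeta)|\le C(1+|\zeta|)^3e^{2N|\zeta|}$. So $f$ is a trigonometric polynomial of degree at most $2N$, and $\tilde Q_\delta$ is the sum of $-2|\delta|^2f''$ and finitely many terms of the kind written in \eqref{form}. In particular, $\tilde Q_\delta$ is a trigonometric polynomial of degree at most $2N$ if $\delta$ is not polar.

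Now let $\delta$ be polar. By Step 2, all frequencies of $\tilde q$ oblique to $\delta$ belong to nonpolar directions, and hence lie in $S$. At least one such frequency $\beta$ exists, because $\delta$ is not isolated. Apply \eqref{line} in the plane spanned by $\delta$ and $\beta$, and collect the terms that have the same frequency along $\ell$ as $\beta$. This gives
\begin{equation}\label{roots}
\sum_{l\in\Z}\bigl(\delta\cdot(\beta+l\delta)\bigr)\,\tilde q_{\beta+l\delta}\,z^l=0,\qquad z=e^{i\zeta_0},
\end{equation}
for every pole $\zeta_0$ of $\tilde Q_\delta$. The left side is a nonzero Laurent polynomial whose exponents are bounded in terms of $S$. This proves \eqref{form} and the bound on $J$. The polynomial $p$ is real because the poles come in conjugate pairs. Only frequencies oblique to $\delta$ contribute to \eqref{roots}, and for these $\tilde q_\gamma=p_\gamma$. This proves the last assertion.
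\end{proof}

Next we recall the heat invariants. As $t\to+0$,
\[
\operatorname{tr}e^{-tL_0(q)}\sim C_\Omega\, t^{-d/2}\sum_{n\ge0}a_n(q)t^n,\qquad a_n(q)=\int_Fu_n(q)\,dx .
\]
Here $u_n$ is a universal differential polynomial. It is homogeneous of weight $2n$ when $q$ has weight $2$ and each derivative has weight $1$, and
\begin{equation}\label{top}
u_n(q)=\frac{(-q)^n}{n!}+(\text{terms of degree less than }n\text{ in }q).
\end{equation}

\begin{lemma}\label{L4}
If a complex potential, in any dimension $d\ge1$, has the form \eqref{locus}, then each $u_n$, as a function of $s$, has zero residue at $s_0$.
\end{lemma}

\begin{lemma}\label{L5}
In Theorem \ref{T1}, the potential $\tilde q$ satisfies the locus equations of order $m_j$ on the hyperplane $\delta_j\cdot x=\zeta_j$, for every $j$.
\end{lemma}

\begin{theorem}\label{T2}
A real trigonometric polynomial $q$ with no isolated direction is Floquet rigid. The number of translation classes in $\Iso(q)$ is bounded by a constant depending only on $\Omega$ and the set of frequencies of $q$.
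\end{theorem}

\begin{proof}
\emph{Step 1: the orders $m_j$ are bounded.} Let $\delta=\delta_j$, $m=m_j$ and $s_0=\zeta_j/|\delta|$. With $\beta$ as in \eqref{roots}, put
\[
f(s)=\sum_l\sigma_l\,\tilde q_{\beta+l\delta}\,e^{i\sigma_ls},\qquad\sigma_l=(\beta+l\delta)\cdot\delta/|\delta| .
\]
This is a nonzero sum of at most $|S|$ exponentials with real nonzero $\sigma_l$. By Lemma \ref{L5}, $f(s_0+w)+f(s_0-w)=O(w^{2m})$. A nonzero sum of at most $2|S|$ exponentials cannot vanish to order $2|S|$. So if $m\ge|S|$, then $f$ is odd about $s_0$, and likewise about $\bar s_0$. It then has the nonzero imaginary period $2(s_0-\bar s_0)$, which is impossible. Hence $m_j<|S|$. The number of possible collections $(J,\delta_j,m_j)$ is thus bounded, and we fix one of them.

\emph{Step 2: an algebraic variety.} Consider all functions $\hat q$ of the form \eqref{form} that satisfy the locus equations on every polar hyperplane, now with arbitrary complex $p\in\C^S$ and $z_j\in\C\setminus\{0\}$, the pairs $(\delta_j,z_j)$ being distinct. The $j$th term of \eqref{form} is even about its polar hyperplane, and the terms with orthogonal directions are constant along $\delta_j$. So the locus equations are finitely many rational equations in $(p,z)$, whose denominators do not vanish on this parameter set.

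We claim that
\begin{equation}\label{shift}
a_n(\hat q):=\int_Fu_n(\hat q)(x+i\eta)\,dx
\end{equation}
has the same value for all $\eta\in\R^d$ with $\delta_j\cdot\eta\ne\im\zeta_j$ for every $j$. By Cauchy's theorem it is locally constant. Moving $\eta$ along $\delta=\delta_j$ does not affect the other polar directions. Integrate first over the subtorus of $F$ orthogonal to $\delta$. The result is a periodic meromorphic function of $\delta\cdot(x+i\eta)$, and by Lemma \ref{L4} it has no residues. So \eqref{shift} does not change when a pole is crossed, and the claim follows.

If all $\delta_j\cdot\eta$ are large and positive, we may use the expansions
\[
\frac1{4\sin^2\frac12(\delta_j\cdot x-\zeta_j)}=-\sum_{l\ge1}l\,z_j^{-l}e^{il\delta_j\cdot x}.
\]
The distinct $\delta_j$ are linearly independent, so only finitely many terms contribute to \eqref{shift}. Thus $a_n(\hat q)$ is a polynomial in the $p_\gamma$ and the $z_j^{-1}$.

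The theorem of Duistermaat and van der Kallen \cite{DK} states that if $p$ is a complex trigonometric polynomial with $\int_Fp^n\,dx=0$ for all $n\ge1$, then $0$ is not in the convex hull of the frequencies of $p$. By Hilbert's basis theorem, for $p\in\C^S$ it is enough to assume this for $n\le n_0(S)$. Let $Z$ be the quasi-affine variety of those $(p,z)$ that satisfy the locus equations and
\begin{equation}\label{Z}
a_n(\hat q)=a_n(q),\qquad1\le n\le n_0 .
\end{equation}
It contains all elements of $\Iso(q)$ with the fixed collection $(J,\delta_j,m_j)$, and it is invariant under complex translations of $\hat q$.

\emph{Step 3: boundedness on $Z$.} Call a nonconstant monomial $g=\prod_{\gamma\in S} p_\gamma^{n_\gamma}$ \emph{invariant} if $\sum n_\gamma\gamma=0$. By Gordan's lemma, all invariant monomials are products of those in some finite set $\mathcal G$. Put $|p|=\max|p_\gamma|$. Then
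\begin{equation}\label{nu}
\nu(p):=\inf_{\eta\in\R^d}|p(\cdot+i\eta)|=\max_{g\in\mathcal G}|g(p)|^{1/\deg g}.
\end{equation}
Indeed, by linear programming duality, $\log\nu(p)$ is the maximum of $\sum\lambda_\gamma\log|p_\gamma|$ over the polytope $\lambda_\gamma\ge0$, $\sum\lambda_\gamma=1$, $\sum\lambda_\gamma\gamma=0$, and this polytope has rational vertices. In particular $\nu$ is continuous, and $\nu(p)=0$ if $0$ is not in the convex hull of the frequencies of $p$.

Suppose that $\nu=\nu(p)\to\infty$ along a sequence in $Z$. Translate each element so that $|p|\le2\nu$. After a further bounded imaginary translation we have $|\im\zeta_j|\ge1$ for all $j$, and $|p|\le C\nu$. The sum in \eqref{form} and each of its derivatives are now uniformly bounded on $\R^d$. By \eqref{top} and \eqref{Z},
\[
\int_Fp^n\,dx=O(\nu^{n-1}),\qquad1\le n\le n_0 .
\]
A subsequence of $p/\nu$ therefore converges to some $p_\infty$ with $\nu(p_\infty)=1$ and $\int_Fp_\infty^n\,dx=0$ for $1\le n\le n_0$. This contradicts the choice of $n_0$. Hence every $g\in\mathcal G$ is bounded on $Z$. (Terms of highest degree are used in a similar way in the inverse eigenvalue problem for matrices \cite{Fr}.)

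\emph{Step 4: counting.} A bounded regular function on an irreducible complex variety is constant. By B\'ezout's inequality, the number of irreducible components of $Z$ has a bound independent of the right sides of \eqref{Z}. So the vector $(g(p))_{g\in\mathcal G}$ takes a bounded number of values on $Z$.

Suppose that two real polynomials $p,p'$ give the same vector. Then $|p_\gamma|^2=p_\gamma p_{-\gamma}=|p'_\gamma|^2$. On their common set of frequencies the numbers $\chi_\gamma=p'_\gamma/p_\gamma$ have modulus one and satisfy $\chi_{-\gamma}=\chi_\gamma^{-1}$. It follows that $\prod\chi_\gamma^{n_\gamma}=1$ for every integer relation $\sum n_\gamma\gamma=0$. So $\chi$ extends to a character $\gamma\mapsto e^{i\gamma\cdot a}$ of $\Gamma$, with $a\in\R^d$, and $p'=p(\cdot+a)$.

Thus, after a translation, the polynomial part of $\tilde q$ belongs to a list of bounded length. The last assertion of Theorem \ref{T1} completes the proof.
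\end{proof}

\begin{theorem}\label{T3}
Let $q$ be a real trigonometric polynomial, let $\delta_1,\dots,\delta_r$ be its isolated directions, and let $P$ be the span of the other directions. Then $\Iso(q^P)$ is finite modulo translations, and $\Iso(q)$ consists exactly of the potentials
\begin{equation}\label{product}
f(x)+\sum_{j=1}^r\tilde Q_j(\delta_j\cdot x),
\end{equation}
where $f\in\Iso(q^P)$ and $-|\delta_j|^2d^2/d\zeta^2+\tilde Q_j$ has the same band functions as $-|\delta_j|^2d^2/d\zeta^2+Q_{\delta_j}$. The potential $q$ is Floquet rigid if and only if $r=0$.
\end{theorem}

\begin{proof}
The potential $q^P$ has no isolated direction, so Theorem \ref{T2} applies to it. By Lemma \ref{L1}, every element of $\Iso(q)$ has the form \eqref{product}.

Conversely, for a potential \eqref{product} the operator $L_k$ splits in the Fourier basis over the cosets of $(\Gamma\cap P)\oplus\Z\delta_1\oplus\dots\oplus\Z\delta_r$. This sum is orthogonal, so the variables separate on each coset. The eigenvalues there are sums of band functions of the summands of \eqref{product} and a number independent of the potential. Hence \eqref{product} belongs to $\Iso(q)$.

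A nonconstant trigonometric polynomial of one variable has at least two open gaps, since one-gap potentials are elliptic functions \cite{Ho}. Its isospectral torus thus has dimension at least two, and it consists of bounded functions by Lemma \ref{L2}. So $q$ is not rigid if $r\ge1$.
\end{proof}

\begin{remark}
Under condition \eqref{lattice}, two real-analytic potentials for which the operators $L_0$ have the same spectrum have the same band functions \cite{ERT}. For such lattices, therefore, the periodic spectrum alone determines a trigonometric polynomial with no isolated direction, among all real-analytic potentials, up to translations and finitely many possibilities.
\end{remark}

\section{Proofs of the Lemmas}

\subsection*{Proof of Lemma \ref{L1}}

If $k$ ranges over a ball in $\C^d$ centred at $0$ and $\lambda$ is sufficiently negative, then $\operatorname{tr}(L_k(q)-\lambda)^{-d}$ is holomorphic in $k$. It agrees with the same trace for $\tilde q$ when $k$ is real, and hence for all $k$ in the ball. For fixed $k$ it is meromorphic in $\lambda$, and its poles give the eigenvalues and their algebraic multiplicities. This proves the first assertion.

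For the second we send the quasimomentum to infinity in an imaginary direction, as in \cite{KT}. By induction it is enough to treat a hyperplane $P=e^\perp$, $|e|=1$; the last step $P=\{0\}$ gives the mean value. The set $e\cdot\Gamma$ is discrete. For real $\kappa\in P$,
\[
L_{\kappa+i\rho e}(q)+\rho^2=L_\kappa(q)+2i\rho D_e,\qquad D_e=-ie\cdot\nabla .
\]
Let $\Pi$ be the projection onto $\ker D_e$. The block of this operator on $\ker D_e$ is $L_\kappa(q^P)$, and the off-diagonal blocks are bounded independently of $\rho$. For bounded $\mu$, the complementary block minus $\mu$ has an inverse of norm $O(\rho^{-1})$ as $\rho\to\infty$. So the resolvent converges in norm to $(L_\kappa(q^P)-\mu)^{-1}\Pi$, locally uniformly off the spectrum of $L_\kappa(q^P)$. The ranks of the Riesz projections converge as well, and they determine the eigenvalues of $L_\kappa(q^P)$ with their multiplicities. \qed

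\subsection*{Proof of Lemma \ref{L2}}

Theta functions of infinite genus for Hill's equation are due to McKean and Trubowitz \cite{MT}. Since we need a growth estimate, we construct $\tau$ as a limit. Let $\varepsilon_n$ be the length of the $n$th gap. Appendix A gives
\begin{equation}\label{gaps}
\varepsilon_n\le C^nn^{-n/N}.
\end{equation}
By \cite{Ko}, there is a homeomorphism from the real $L_2$ potentials of zero mean onto $\ell^2(\mathbb N;\R^2)$ whose $n$th coordinate has norm equal to half the $n$th gap length. Truncating the coordinates of $\tilde Q$, we obtain potentials $Q_M\to\tilde Q$ in $L_2$ with gap lengths $\varepsilon_1,\dots,\varepsilon_M,0,0,\dots$. The ends of the $n$th gap depend continuously on the potential and equal $n^2/4+O(1)$, uniformly on bounded sets of $L_2$. Hence all bands of all $Q_M$ have length at least some $b>0$.

Let $I$ be the set of indices of the open gaps of $Q_M$. Let $iB$ be the period matrix of its hyperelliptic spectral curve, with $a$-cycles around the gaps. Then $B$ is real and positive definite. The Its--Matveev formula \cite{IM} states that $Q_M=-2(\log\tau_M)''$, where
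\[
\tau_M(\zeta)=\sum_{l\in\Z^I}\exp\Bigl(-\pi\,l\cdot Bl+i\sum_{n\in I}l_n(n\zeta+\phi_n)\Bigr),\qquad\phi_n\in\R .
\]
Moreover, all solutions of $-\psi''+Q_M\psi=\lambda\psi$ are meromorphic in $\zeta$.

We claim that
\begin{equation}\label{period}
\pi\,l\cdot Bl\ge\sum_{n\in I}h_nl_n^2\quad(l\in\R^I),\qquad h_n=\log(1+b/\varepsilon_n).
\end{equation}
By Riemann's bilinear relations, $l\cdot Bl=\frac i2\int\omega\wedge\bar\omega$, where $\omega$ is the holomorphic differential with $a$-periods $l_n$. Let $\lambda_n$ be the midpoint of the $n$th gap. The substitution $\lambda=\lambda_n+\frac14\varepsilon_n(w+w^{-1})$ maps the annulus $|\log|w||<h_n$ onto the interior of an ellipse which extends beyond the gap by at most $b/4$ on each side. These annuli therefore embed disjointly in the curve. On the $n$th annulus the coefficient of $dw/w$ in $\omega$ is $\pm l_n/(2\pi i)$. By orthogonality of the powers of $w$, this annulus contributes at least $h_nl_n^2/\pi$ to the integral. This proves \eqref{period}.

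By \eqref{gaps}, $h_n\ge cn$ and $h_n\ge(n/N)\log n-Cn$. By \eqref{period},
\[
|\tau_M(\zeta)|\le\prod_{n\in I}\sum_{l\in\Z}e^{-h_nl^2+n|l\eta|}.
\]
For $n>C_1e^{N|\eta|}$ we have $h_n\ge n|\eta|+n$, so the $n$th factor is at most $1+Ce^{-n}$. Each remaining factor is at most $Ce^{Cn\eta^2}$. This gives \eqref{growth} for $\tau_M$, uniformly in $M$.

Inequality \eqref{period} also gives a lower bound. The function $\sum_le^{-\pi l\cdot Bl+il\cdot\phi}$ on the real torus is the convolution of $\prod_n\sum_{l\in\Z} e^{-h_nl^2+il\phi_n}$ with a Gaussian probability measure. Each factor of this product is positive and equals $1+O(e^{-cn})$. Hence $\tau_M\ge c>0$ on $\R$, uniformly in $M$. By Montel's theorem a subsequence of $\tau_M$ converges to a function $\tau$ with the required properties.

On a small circle around a zero of $\tau$, this subsequence of $Q_M$ converges uniformly to $\tilde Q$. So the equation $-\psi''+\tilde Q\psi=\lambda\psi$ has trivial monodromy along the circle for every $\lambda$. By \cite[Proposition 3.3]{DG}, at a double pole this property is equivalent to \eqref{locus}. \qed

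\subsection*{Proof of Lemma \ref{L3}}

We first describe an invariant that will also be used for Lemma \ref{L5}. We work in the plane $P$. Fix $\gamma\in\Gamma\cap P$, $\gamma\ne0$, and a unit vector $e\perp\gamma$. Put
\[
k=(\kappa-\tfrac12)\gamma+i\rho e,\qquad\lambda=-\rho^2+(\kappa^2+\tfrac14)|\gamma|^2+\mu,
\]
where $\rho\to+\infty$ and $(\kappa,\mu)$ lies in a small fixed bidisc about $0\in\C^2$. Constants may depend on $\gamma$. In the Fourier basis $L_k(0)-\lambda$ is diagonal, with entries
\begin{equation}\label{E}
E_\alpha=A_\alpha+2i\rho\,e\cdot\alpha,\qquad
A_\alpha=\alpha\cdot(\alpha-\gamma)+\kappa(2\alpha-\gamma)\cdot\gamma-\mu .
\end{equation}
For $\alpha\notin\R\gamma$ we have $|E_\alpha|\ge c\rho$: use the imaginary part if $|\alpha|^2\le\rho$, and the real part otherwise. For $\alpha\in\R\gamma\setminus\{0,\gamma\}$ we have $|E_\alpha|\ge c$.

Let $\Pi$ and $\Pi_0$ be the projections onto the frequencies in $\R\gamma$ and in $\{0,\gamma\}$. Let $G$ be the diagonal operator with entries $E_\alpha^{-1}$ for $\alpha\ne0,\gamma$, and $0$ otherwise. Suppose that $L_k$, with the given potential, is similar to $L_k(0)+V$. Here $V=V(\kappa,\rho)$ is assumed to be uniformly bounded and holomorphic in $\kappa$, with $\Pi V\Pi=O(\rho^{-1})$. Then
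\begin{equation}\label{small}
\Pi_0V\Pi_0,\quad\Pi_0VG,\quad GV\Pi_0,\quad GVG\quad\text{are }O(\rho^{-1}).
\end{equation}
Therefore the series
\begin{equation}\label{T}
T=\sum_{n\ge0}\Pi_0V(-GV)^n\Pi_0
\end{equation}
converges, and its $n$th term has norm at most $(C/\rho)^{\lfloor n/2\rfloor+1}$. Suppose that, for some $j\ge1$, the product $\rho^{2j}T_{\gamma0}T_{0\gamma}$ converges uniformly on the bidisc. We show in Appendix B that the number
\begin{equation}\label{inv}
I_j(\gamma)=\lim_{\rho\to\infty}\rho^{2j}\,|T_{\gamma0}T_{0\gamma}|\Big|_{\kappa=\mu=0}
\end{equation}
is then determined by the band functions.

Now let $V$ be multiplication by $q^P$ or by $\tilde q^P$. Then $V$ is smooth and $V=\partial_ef$ with $f$ real, smooth and periodic, $\Pi f=0$. The term $n=0$ of \eqref{T} vanishes. For $\alpha\notin\R\gamma$,
\begin{equation}\label{expand}
\frac1{E_\alpha}=\frac1{2i\rho\,e\cdot\alpha}+\frac{A_\alpha}{4\rho^2(e\cdot\alpha)^2}+O\bigl(\rho^{-3}(1+|\alpha|)^4\bigr).
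\end{equation}
Hence $GV\Pi_0=(2\rho)^{-1}f\Pi_0+O(\rho^{-2})$ and $\Pi_0VG=-(2\rho)^{-1}\Pi_0f+O(\rho^{-2})$. The functions $fV$ and $f^2V$ are derivatives along $e$, so $\Pi fV\Pi=\Pi f^2V\Pi=0$. It follows that $\Pi VGV\Pi_0=O(\rho^{-2})$, and that the terms $n=2,3$ are $O(\rho^{-3})$. So is the sum of the terms with $n\ge4$. Thus
\[
T_{\gamma0}=-\sum_{\alpha+\beta=\gamma}\frac{V_\alpha V_\beta}{E_\alpha}+O(\rho^{-3}),
\]
where $V_\alpha$ are the Fourier coefficients of $V$ and $\alpha\notin\R\gamma$.

The first term of \eqref{expand} cancels under the exchange of $\alpha$ and $\beta$. At $\kappa=\mu=0$ we have $A_\alpha=-\alpha\cdot\beta$, and $(e\cdot\alpha)^2=(\alpha\wedge\beta)^2/|\gamma|^2$. So $\rho^2T_{\gamma0}$ converges uniformly, with limit $\frac14|\gamma|^2W_\gamma(V)$ at the origin. In the same way $\rho^2T_{0\gamma}$ converges uniformly, with the conjugate limit at the origin. Hence $I_2(\gamma)=\frac1{16}|\gamma|^4|W_\gamma(V)|^2$, which proves the lemma. \qed

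\medskip
Up to a factor, $W_\gamma$ is a Fourier coefficient of $|\nabla f|^2$. The role of $|\nabla f|^2$ as the second order correction to a directional potential was established in \cite{ERT} and \cite{V1}.

\subsection*{Proof of Lemma \ref{L4}}

We combine the invariant space of Laurent series from \cite[Section 3]{CFV} with a commutator expansion of the heat kernel, as in \cite{HP}. Let $s_0=0$, $H_0=-\Delta+m(m+1)s^{-2}$, $H=H_0+v$, and
\[
\mathcal E=\{-m,-m+2,\dots,m\}\cup\{m+1,m+2,\dots\}.
\]
The Laurent series in $s$ with exponents in $\mathcal E$, and with coefficients depending on the other variables, form a space which is preserved by $H_0$. By \eqref{locus}, it is also preserved by multiplication by $v$. No two elements of $\mathcal E$ have sum $-1$.

Put $\mathcal K_*=(4\pi t)^{-d/2}e^{-(x-x')^2/4t}$, and let $s'$ be the $s$-coordinate of $x'$. The classical kernel
\begin{equation}\label{K0}
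\mathcal K_0=\mathcal K_*\sum_{l=0}^m\frac{(m+l)!}{l!\,(m-l)!}\Bigl(-\frac t{ss'}\Bigr)^l
\end{equation}
satisfies $(\partial_t+H_0)\mathcal K_0=0$. In terms of modified Bessel functions, its dependence on $s,s'$ is given by the factor
\[
e^{-(s^2+s'^2)/4t}\sqrt{\pi z/2}\,\bigl(I_{m+1/2}(z)+I_{-m-1/2}(z)\bigr),\qquad z=ss'/2t .
\]
So its exponents in both $s$ and $s'$ belong to $\mathcal E$.

Define differential operators in $x$ by $M_0=1$ and $(l+1)M_{l+1}=M_lH_0-HM_l$. The order of $M_l$ is at most $l$. Expand about $x=x'$, where $s'\ne0$, and give $t$ weight $2$ and $x-x'$ weight $1$. Then $t^lM_l\mathcal K_0/\mathcal K_*$ is a power series in $t$ and $x-x'$, all of whose terms have weight at least $l$. So
\[
f=\sum_{l\ge0}t^lM_l\mathcal K_0/\mathcal K_*
\]
is a well-defined formal power series with constant term $1$. The recursion gives $(\partial_t+H)(\mathcal K_*f)=0$, that is,
\[
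\bigl(t\partial_t+(x-x')\cdot\nabla\bigr)f=-tHf .
\]
This is the transport equation that defines the heat coefficients, and its solution with constant term $1$ is unique. Hence $u_n$ is the coefficient of $t^n$ in $f|_{x=x'}$. Each $M_l\mathcal K_0$ has exponents in $\mathcal E$ in both $s$ and $s'$, so its restriction to $x=x'$ contains no term $s^{-1}$. \qed

\subsection*{Proof of Lemma \ref{L5}}

Let $\delta$ be polar, $s=\delta\cdot x/|\delta|$ and $Q(s)=\tilde Q_\delta(|\delta|s)$. Let $s_0$ be a pole of $Q$. By Lemma \ref{L2}, $Q$ satisfies \eqref{locus} at $s_0$ with the corresponding order $m$. The difference $\tilde q-Q$ is the sum of the functions $r=\tilde q^P-Q$ over the finitely many planes $P$ spanned by $\delta$ and another direction. So it is enough to prove that, in each such plane,
\begin{equation}\label{goal}
\partial_s^{2l-1}r(s_0,y)=0,\qquad1\le l\le m,
\end{equation}
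where $(s,y)$ are orthonormal coordinates in $P$. By Theorem \ref{T1}, $r=r^*(s,y)+r^0(y)$, where $r^*$ is a trigonometric polynomial whose frequencies are oblique to $\delta$.

\emph{Step 1: removal of $Q$.} We use formal pseudodifferential operators in $\partial=\partial_s$ (see \cite{Di}). Put $\mathcal L=\partial^2-Q$. There are series
\[
K=1+\sum_{l\ge1}w_l(s)\partial^{-l},\qquad\Lambda=\partial^2+\sum_{l\ge1}c_l\partial^{-l},
\]
with real periodic $w_l$ and real constants $c_l$, such that $\mathcal LK=K\Lambda$. Indeed, with $w_0=1$ this equation reads
\[
2w_{l+1}'=-w_l''+Qw_l+c_1w_{l-1}+\dots+c_lw_0 .
\]
The right side has zero mean for $l=0$, and for $l\ge1$ we choose $c_l$ so that it has zero mean. Write
\begin{equation}\label{dress}
K^{-1}rK=r+\sum_{l\ge1}r_l(s,y)\partial^{-l}.
\end{equation}
The $r_l$ are real, smooth and periodic. Since $r^0$ commutes with $K$, their frequencies lie in the finitely many sets $\beta+\Z\delta$, where $\beta$ is a frequency of $r^*$.

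\emph{Step 2: all $r_j$ are trigonometric polynomials.} Assume this for $r_1,\dots,r_{j-1}$. Take $\gamma=\beta+n\delta$ with $|n|$ large. Then $\gamma$ is parallel to no direction of $q$. We use the notation of the proof of Lemma \ref{L3}, and denote by $k_s,e_s$ the $s$-components of $k,e$. Note that $e_s\ne0$.

Replace $\partial$ by the operator $\partial_s+ik_s$ on the torus. Its inverse has norm $O(\rho^{-1})$. The truncation $K'$ of $K$ after the term $\partial^{-j-2}$ is then invertible in $L_2$ and in $H^2$, and it commutes with $\partial_y$. By iterating $\partial^{-1}f=f\partial^{-1}-\partial^{-1}f'\partial^{-1}$, we see that the formal identities hold with remainders that are small in operator norm. We obtain $K'^{-1}L_k(\tilde q^P)K'=L_k(0)+V'+V''$, where
\[
V'=r+\sum_{l<j}r_l\partial^{-l}-\sum_{l\le j}c_l\partial^{-l},\qquad
V''=r_j\partial^{-j}+O(\rho^{-j-1}).
\]
Since $\Pi r\Pi=0$, both $V'$ and $V''$ satisfy \eqref{small}. The matrix entries $V'_{\alpha\alpha'}$ vanish for $|(\alpha-\alpha')\cdot\delta|>R$, with $R$ independent of $\gamma$.

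Let $|\gamma\cdot\delta|>2jR$, and substitute $V=V'+V''$ in \eqref{T}. The terms with more than $2j$ factors $V$ sum to $O(\rho^{-j-1})$. Products of at most $2j$ factors $V'$ do not contribute to $T_{\gamma0}$ or $T_{0\gamma}$. A product containing $V''$ and at least one more factor is $O(\rho^{-j-1})$, by \eqref{small} applied at one of its ends. Only $\Pi_0V''\Pi_0$ remains. Since $ik_s=-\rho e_s+O(1)$,
\[
\rho^jT_{\gamma0}\to(-e_s)^{-j}(r_j)_\gamma,\qquad
\rho^jT_{0\gamma}\to(-e_s)^{-j}(r_j)_{-\gamma}.
\]
Thus $I_j(\gamma)=e_s^{-2j}|(r_j)_\gamma|^2$. For the potential $q^P$ the same argument, with $V'=q^P$ and $V''=0$, gives $I_j(\gamma)=0$ for large $|n|$. Hence $(r_j)_\gamma=0$ for large $|n|$, which completes the induction.

\emph{Step 3: residues.} Fix a real $y$ and continue the $w_l$ along a path to a punctured neighbourhood of $s_0$. Identity \eqref{dress} persists. By Step 2, the coefficients on its right side are holomorphic at $s_0$.

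For a formal operator $A$ with coefficients meromorphic at $s_0$, let $\Tr A$ be the residue at $s_0$ of the coefficient of $\partial^{-1}$. We use two standard facts (see \cite{Di}). First, the coefficient of $\partial^{-1}$ in a commutator is the derivative of a differential polynomial in the coefficients (Adler), so $\Tr AB=\Tr BA$. Second, the coefficient of $\partial^{-1}$ in $\mathcal L^{n-1/2}$ is a nonzero multiple of $u_n(Q)$ (Gelfand and Dickey). Integer powers of $\mathcal L$ are differential operators, so Lemma \ref{L4} gives $\Tr\mathcal L^{l/2}=0$ for all $l\ge1$.

We check by induction that the $w_l$ are meromorphic at $s_0$. Suppose that $w_0,\dots,w_l$ are, and let $K_l$ be the truncation of $K$ after $\partial^{-l}$. Then $K_l^{-1}\mathcal LK_l=\Lambda-2w_{l+1}'\partial^{-l}+\cdots$, and so
\[
K_l^{-1}\mathcal L^{(l+1)/2}K_l=\Lambda^{(l+1)/2}-(l+1)w_{l+1}'\partial^{-1}+\cdots,
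\]
where the dots denote terms of lower order. Applying $\Tr$, we see that the meromorphic function $w_{l+1}'$ has no residue. Hence $w_{l+1}$ is meromorphic.

Consequently
\[
\Tr\bigl(r\mathcal L^{n-1/2}\bigr)=\Tr\bigl(K^{-1}rK\,\Lambda^{n-1/2}\bigr)=0,
\]
that is, $r\,u_n(Q)$ has no residue at $s_0$. Put $\sigma=s-s_0$. By \eqref{locus} and the homogeneity of $u_n$,
\[
u_n(Q)=\sigma^{-2n}\bigl(f_n(\sigma^2)+O(\sigma^{2m+3})\bigr),
\]
with $f_n$ holomorphic. The number $f_n(0)$ is the same as for the potential $m(m+1)\sigma^{-2}$, so by \eqref{K0} it is nonzero for $n\le m$. Taking $n=1,\dots,m$ in turn, we obtain \eqref{goal}. \qed

\section{Appendices}

\subsection*{Appendix A. Proof of (\ref{gaps})}

Estimates of this type are classical; we include a short proof. It is enough to consider large $n$. The ends of the $n$th gap are $n^2/4+\mu^\pm$, where $|\mu^\pm|\le\sup|Q|$. The numbers $\mu^\pm$ are eigenvalues of the matrix
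\[
H=\operatorname{diag}\bigl(j(j-n)\bigr)+(Q_{j-l}),
\]
written in the basis $e^{i(j-n/2)\zeta}$, where $Q_l$ are the Fourier coefficients of $Q$. Choose unit eigenvectors $\varphi^\pm$ that represent real functions, so that $\varphi^\pm_{n-j}=\overline{\varphi^\pm_j}$. Since $|j(j-n)|\ge n-1$ for $j\ne0,n$, we have $\sum_{j\ne0,n}|\varphi^\pm_j|^2=O(n^{-2})$, and therefore $|\varphi_0^\pm|^2\to\frac12$.

For $|j-n/2|\le n/4$ the eigenvalue equation gives
\[
|\varphi_j^\pm|\le Cn^{-2}\max_{|l|\le N}|\varphi^\pm_{j+l}| .
\]
Iterating $\lfloor n/4N\rfloor-2$ times, we get $|\varphi_j^\pm|\le C^nn^{-n/2N}$ for $|j-n/2|\le N$. Let $\chi$ be the projection onto the indices $j\le n/2$. The commutator $[H,\chi]$ involves only indices with $|j-n/2|\le N$. Hence
\[
\varepsilon_n\,|(\chi\varphi^+,\varphi^-)|=|([H,\chi]\varphi^+,\varphi^-)|\le C^nn^{-n/N}.
\]
Since $|(\chi\varphi^+,\varphi^-)|\to\frac12$, this proves \eqref{gaps}.

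\subsection*{Appendix B. Proof of the invariance of (\ref{inv})}

By \eqref{E}, \eqref{T} and the Schur complement formula, $\lambda$ is an eigenvalue of $L_k$ exactly when
\begin{equation}\label{det}
(-\kappa|\gamma|^2-\mu+T_{00})(\kappa|\gamma|^2-\mu+T_{\gamma\gamma})=T_{\gamma0}T_{0\gamma}.
\end{equation}
The matrix $T$ is holomorphic in $(\kappa,\mu)$ and tends to zero uniformly. Its derivatives therefore tend to zero on a smaller bidisc.

For $\kappa$ in a small fixed disc and $\rho$ large, Rouch\'e's theorem shows that \eqref{det} has exactly two small roots $\mu_1,\mu_2$. The function $\mathcal D(\kappa)=(\mu_1-\mu_2)^2$ is holomorphic, and by Lemma \ref{L1} it is determined by the band functions. It converges to $4|\gamma|^4\kappa^2$, so it has exactly two small zeros $\kappa_\pm(\rho)$, counted with multiplicity.

By the inverse function theorem, both factors on the left of \eqref{det} vanish at a point $(\kappa_0,\mu_0)$ that tends to the origin. Substitute $\kappa=\kappa_0+\rho^{-j}w$ and $\mu=\mu_0+\rho^{-j}z$, and multiply \eqref{det} by $\rho^{2j}$. Locally uniformly in $(w,z)$, the equation tends to $z^2-|\gamma|^4w^2=c$, where $c$ is a constant with $|c|=I_j(\gamma)$. Thus
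\[
\rho^{2j}\mathcal D(\kappa_0+\rho^{-j}w)\to4(|\gamma|^4w^2+c).
\]
By Hurwitz's theorem,
\[
I_j(\gamma)=\tfrac14|\gamma|^4\lim_{\rho\to\infty}\rho^{2j}\,|\kappa_+(\rho)-\kappa_-(\rho)|^2 .
\]
The right side is determined by the band functions.

\end{document}
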